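\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\a{\alpha}
\def\ha{{\hat\alpha}}
\def\e{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Carleson measures for Hardy spaces on the bidisc]
{Carleson measures for Hardy spaces on the bidisc need not satisfy Chang's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a measure on the bidisc which is a Carleson measure for every holomorphic Hardy space $H^p$, $0<p<\infty$, but violates Chang's open set condition. This answers in the negative the question whether that condition is necessary. We also show that the class of Carleson measures for $H^p$ grows strictly with $p$, and we determine all sets of exponents that can occur. Finally, $L^p$-$L^q(\mu)$ boundedness of the Cauchy integral is equivalent to that of the Poisson integral, for all $\mu$, exactly when $p<q$.
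\end{abstract}

\maketitle

\section{Introduction}

This paper compares two integral operators on the bidisc $\D^2$, one with a holomorphic kernel and one with a positive kernel. They are the Cauchy integral
\[
Tf(z,w)=\int_{\T^2}\frac{f(\zeta)}{(1-z\bar\zeta_1)(1-w\bar\zeta_2)}\,d\sigma(\zeta)
\]
and the Poisson integral
\[
Sf(z,w)=\int_{\T^2}\frac{(1-|z|^2)(1-|w|^2)}{|1-z\bar\zeta_1|^2|1-w\bar\zeta_2|^2}f(\zeta)\,d\sigma(\zeta),
\]
where $\sigma$ is the normalized Lebesgue measure on the torus $\T^2$.

For $0<p<\infty$, the Hardy space $H^p$ consists of the holomorphic functions $F$ on $\D^2$ with
$\|F\|_p^p=\sup_{r<1}\int|F(r\zeta)|^p\,d\sigma(\zeta)<\infty$.
All measures are finite positive Borel measures. For a measure $\mu$ on $\D^2$ put
\[
N_p(\mu)=\sup\{\|F\|_{L^p(\mu)}: F\in H^p,\ \|F\|_p\le1\}.
\]
We call $\mu$ a \emph{Carleson measure for $H^p$} if $N_p(\mu)<\infty$.

In one variable these measures were described by Carleson \cite{C1} in 1962. In 1974 he showed \cite{C2} that the analogous condition on rectangles is not sufficient on the bidisc. In 1979, Chang \cite{Ch} found the correct condition for the operator $S$. To state the two positive results, let $I_z$ be the open arc centered at $z/|z|$ of normalized length $1-|z|$, with $I_0=\T$.

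\begin{thma}[Carleson]
Let $\mu$ be a measure on $\D$. The following are equivalent.
\begin{itemize}
\item[(i)] $H^p(\D)\subset L^p(\mu)$ for some, or for all, $p\in(0,\infty)$.
\item[(ii)] The Poisson integral is bounded from $L^2(\T)$ to $L^2(\mu)$.
\item[(iii)] $\mu\{z:I_z\subset I\}\le C|I|$ for all arcs $I$.
\end{itemize}
\end{thma}

\begin{thmb}[Chang]
Let $\mu$ be a measure on $\D^2$ and let $1<p<\infty$. The following are equivalent.
\begin{itemize}
\item[(i)] $S$ is bounded from $L^p(\T^2)$ to $L^p(\mu)$.
\item[(ii)] There is a constant $C$ such that, for all open sets $U\subset\T^2$,
\begin{equation}\label{eq:chang}
\mu\{(z,w): I_z\times I_w\subset U\}\le C\sigma(U).
\end{equation}
\end{itemize}
\end{thmb}

By subharmonicity, \eqref{eq:chang} makes $\mu$ a Carleson measure for every $H^p$. To our knowledge the converse has remained open. Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite[Section 2]{MPVZ} state the problem for $H^2$ and expect a positive answer. They explain that such an answer would follow by adapting the argument of Ferguson and Lacey \cite{FL}, but that this argument has a gap. For the Dirichlet space much more is known: its Carleson measures were characterized on the bidisc in \cite{AMPS}, on the tridisc in \cite{MPVZ}, and recently in every dimension in \cite{PP}. Those characterizations do not cover the Hardy space.

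We show that the answer is negative, and that the independence of $p$ in Theorem A fails as well.

\begin{theorem}\label{thm:1}
There is a measure on $\D^2$ which is a Carleson measure for $H^p$ for every $0<p<\infty$ and does not satisfy \eqref{eq:chang}.
\end{theorem}

\begin{theorem}\label{thm:2}
Let $\mathcal P\subset(0,\infty)$. The following are equivalent.
\begin{itemize}
\item[(i)] $\mathcal P=\{p:N_p(\mu)<\infty\}$ for some measure $\mu$ on $\D^2$.
\item[(ii)] $\mathcal P$ is one of the sets $\emptyset$, $(0,\infty)$, $(p_0,\infty)$, $[p_0,\infty)$, where $0<p_0<\infty$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:3}
Let $1<p<\infty$ and $0<q<\infty$. The following are equivalent.
\begin{itemize}
\item[(i)] For every measure $\mu$ on $\D^2$, the operator $T$ is bounded from $L^p(\T^2)$ to $L^q(\mu)$ if and only if $S$ is.
\item[(ii)] $p<q$.
\end{itemize}
\end{theorem}

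The implication (ii)$\Rightarrow$(i) in Theorem \ref{thm:3} is a routine consequence of Duren's theorem \cite{D}; the new part is its converse. We do not obtain a geometric characterization of the Carleson measures for $H^p$. By Theorem \ref{thm:2}, any such characterization must involve $p$.

A related comparison appears in the work of Zhao and Zhou \cite{ZZ} on Forelli-Rudin type operators on the ball, where the holomorphic and the positive kernel have the same $L^p$-$L^q$ behavior. They treat the holomorphic operator by identifying its range, which turns boundedness into an embedding problem, and they obtain upper bounds from Schur's tests. Two similar steps appear here, where they separate the two kernels. The range of $T$ is $H^p$. For our measures, $S$ splits into a large part which almost vanishes on this range and a remainder which Schur's test controls.

Several ingredients are borrowed. The branching pattern of the measures, with the recursion $\rho\mapsto\rho-\rho^2/4$, is that of Carleson's counterexample as presented by Tao \cite{Tao}. We change the rule that decides which branches survive, using the classical fact that a function of $\zeta_1\bar\zeta_2$ with mean zero annihilates holomorphic functions (see \cite{R}). We also use Hardy martingales \cite{Gl} and the standard substitution of lacunary powers for independent variables, as in \cite{B}.

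Section 2 contains the tools and the definition of the measures. Section 3 gives the upper estimates. Section 4 gives the lower estimates and the proofs of the three theorems. Section 5 has applications to reflections, weak factorization and polydiscs.

\section{Preliminaries}

\subsection{Hardy spaces}

Polynomials are dense in $H^p$, so by Fatou's lemma it suffices to test embeddings on polynomials. For $1<p<\infty$, the M.~Riesz theorem shows that $T$ maps $L^p(\T^2)$ boundedly onto $H^p$, and both $T$ and $S$ reproduce functions in $H^p$ from their boundary values. Hence $T:L^p(\T^2)\to L^q(\mu)$ is bounded if and only if $H^p$ embeds boundedly into $L^q(\mu)$, and this holds whenever $S$ is bounded.

\begin{lemma}[see \cite{KX,K}]\label{lem:int}
Let $0<p_0<p<p_1<\infty$ and $1/p=(1-\theta)/p_0+\theta/p_1$. On the bidisc, the real interpolation space $(H^{p_0},H^{p_1})_{\theta,p}$ equals $H^p$, with equivalent quasi-norms. Consequently
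\[
N_p(\mu)\le C N_{p_0}(\mu)^{1-\theta}N_{p_1}(\mu)^\theta,
\]
where $C$ depends only on the exponents.
\end{lemma}

\subsection{Schur's test and martingale inequalities}

We use Schur's test in the following form, familiar from Cotlar's lemma.

\begin{lemma}\label{lem:schur}
Let $\{P_l\}$ be finitely many orthogonal projections on a Hilbert space, with $\sum_{l'}\|P_lP_{l'}\|\le C$ for each $l$. Then $\sum_l\|P_lg\|^2\le C\|g\|^2$ for all $g$.
\end{lemma}

\begin{proof}
Put $x_l=\|P_lg\|$. Schur's test for the symmetric matrix $(\|P_lP_{l'}\|)$ gives
\[
\Big(\sum_l x_l^2\Big)^2=\Big|\Big\langle g,\sum_lP_lg\Big\rangle\Big|^2
\le\|g\|^2\sum_{l,l'}\|P_lP_{l'}\|x_lx_{l'}\le C\|g\|^2\sum_lx_l^2.\qedhere
\]
\end{proof}

We also need Doob's maximal inequality, Burkholder's inequality
$\|\sum d_k\|_p\le C_p\|(\sum|d_k|^2)^{1/2}\|_p$
for martingale differences and $2\le p<\infty$, and the next lemma of Garsia. All three can be found in \cite{Ga}.

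\begin{lemma}\label{lem:garsia}
Let $1<p<\infty$, and let $Y_1,\dots,Y_m\in L^p$ be nonnegative and adapted to a filtration $(\mathcal H_s)$. Put $Z_s=\E[\sum_{s'>s}Y_{s'}\mid\mathcal H_s]$. Then
\[
\Big\|\sum_sY_s\Big\|_p\le p\,\big\|\max_s(Y_s+Z_s)\big\|_p .
\]
\end{lemma}

\begin{proof}
Let $V_s=Y_1+\dots+Y_s$ and $V_0=0$. Then
\[
V_m^p\le p\sum_sY_sV_s^{p-1}=p\sum_s(V_s^{p-1}-V_{s-1}^{p-1})\sum_{s'\ge s}Y_{s'}.
\]
Thus $\E V_m^p\le p\,\E[V_m^{p-1}\max_s(Y_s+Z_s)]$, and H\"older's inequality finishes the proof.
\end{proof}

\subsection{A family of measures}

Fix integers $n\ge8$ and $R\ge2$, and a positive divisor $L$ of $n$. Constants denoted by $C$ or $c$ never depend on $n$, $L$ or $R$.

\subsubsection*{Two orders on a tree}
Consider the words $\a$ in the letters $0,1$ of length $|\a|\le n$, including the empty word $\emptyset$. Write $\beta\preceq\a$ if $\beta$ is a prefix of $\a$, and $\beta\prec\a$ if it is a proper prefix. Let $\a|k$ be the prefix of length $k$, and let $\ha$ be $\a$ with its last letter removed. The letter $t$ always denotes a word of length $n$.

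Put $K=2^{n+1}-2$. Let $i(\a)\in\{0,\dots,K\}$ be the position of $\a$ in the dictionary order in which a word precedes its extensions and $0$ precedes $1$. Define $j(\a)$ in the same way, but with $1$ preceding $0$. These orders have two properties.
\begin{itemize}
\item[(O1)] $\beta\preceq\a$ if and only if $i(\beta)\le i(\a)$ and $j(\beta)\le j(\a)$.
\item[(O2)] If $i(\ha)<i(\beta)\le i(\a)$ and $l=|\a|$, then $l\le|\beta|$, $\ha=\beta|(l-1)$ and $j(\a)\le j(\beta|l)$. The same holds with $i$ and $j$ interchanged.
\end{itemize}
For (O1), note that if neither word is a prefix of the other, then the two orders rank them oppositely. In (O2), either $\beta=\a$, or $\a=\ha1$ and $\ha0\preceq\beta$; the conclusion holds in both cases.

\subsubsection*{Two martingales in the disc}
Let $\Omega=\T^{K+1}\times\T^{K+1}$ carry its Haar probability measure, with coordinates $\xi_k,\eta_k$, $1\le k\le K+1$, and expectation $\E$. Let $E^1_k$ denote integration in all $\xi_l$ with $l>k$, and $E^2_k$ integration in all $\eta_l$ with $l>k$. Then
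\[
E_\a=E^1_{i(\a)}E^2_{j(\a)}
\]
is the conditional expectation onto the $\sigma$-algebra $\F_\a$ generated by $\xi_1,\dots,\xi_{i(\a)}$ and $\eta_1,\dots,\eta_{j(\a)}$.

Put $r_k=\exp(-R^{-2k-1})$ for $1\le k\le K$, and $r_{K+1}=1$. With $\varphi_a(\zeta)=(\zeta+a)/(1+\bar a\zeta)$, define
\[
z_0=0,\qquad z_k=r_k\,\varphi_{z_{k-1}/r_k}(\xi_k)\quad(1\le k\le K+1).
\]
Thus $|z_k|=r_k$. For $1\le k\le K$ define
\[
u_k=\varphi_{-a_k}\big((z_k/r_k)^{R^{2k}}\big),\qquad a_k=(z_{k-1}/r_k)^{R^{2k}}.
\]
Define $w_k$ and $v_k$ by the same formulas, with $\eta$ in place of $\xi$.

As a function of $\xi_k$, the variable $z_k$ extends holomorphically to the closed disc, with value $z_{k-1}$ at the origin. For $h\in C(\T^2)$ put $\tilde h=h(z_{K+1},w_{K+1})$. Repeated use of the mean value property gives
\begin{equation}\label{eq:mean}
E_\a\tilde h=Sh(z_{i(\a)},w_{j(\a)}).
\end{equation}
Taking $\a=\emptyset$, we see that $(z_{K+1},w_{K+1})$ has law $\sigma$, so $\|\tilde h\|_p=\|h\|_p$.

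As a function of $\xi_k$, the variable $u_k$ is a finite Blaschke product vanishing at the origin. All its nonzero integer powers therefore have mean zero in $\xi_k$. So $u_k$ is uniformly distributed on $\T$ and independent of $(\xi_1,\dots,\xi_{k-1},\eta)$. The analogous statement holds for $v_k$. In particular $(u,v)=(u_1,\dots,u_K,v_1,\dots,v_K)$ is uniformly distributed on $\T^{2K}$, whatever $R$ is.

\subsubsection*{A branching process}
For $\a\ne\emptyset$ define the random sign
\[
\e_\a=\begin{cases}
\sgn\re\big(u_{i(\a)}\overline{v_{j(\a)}}\big)&\text{if $L$ does not divide $|\a|$},\\
\sgn\re\big(u_{i(\a)}v_{j(\a)}\big)&\text{if $L$ divides $|\a|$}.
\end{cases}
\]
It is $\F_\a$-measurable, and
\begin{equation}\label{eq:fair}
E^1_{i(\a)-1}\e_\a=E^2_{j(\a)-1}\e_\a=0.
\end{equation}
Hence the $\e_\a$ with $i(\a)>k$ are independent fair signs, jointly independent of $(\xi_1,\dots,\xi_k,\eta)$. The same holds with the two variables interchanged.

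For $\a\preceq\beta$, let $\chi_{\a,\beta}$ be the indicator of the event that $\e_\gamma=1$ whenever $\a\prec\gamma\preceq\beta$. Put $\chi_\beta=\chi_{\emptyset,\beta}$. Then
\begin{equation}\label{eq:chi}
E^1_{i(\a)}\chi_{\a,\beta}=E^2_{j(\a)}\chi_{\a,\beta}=2^{|\a|-|\beta|}.
\end{equation}
For $0\le l\le n-|\a|$, let $U_{\a,l}$ be the event that $\chi_{\a,\beta}=1$ for some $\beta\succeq\a$ of length $|\a|+l$. It is independent of $\F_\a$. Its probability $\rho_l$ satisfies $\rho_0=1$ and $\rho_{l+1}=\rho_l-\rho_l^2/4$. Thus $1/\rho_{l+1}\ge1/\rho_l+1/4$, and
\begin{equation}\label{eq:surv}
E_\a1_{U_{\a,l}}\le\frac4{l+4}.
\end{equation}

\subsubsection*{The measure}
Define $Q$ on $\Omega\times\{0,1\}^n$ by
\[
\int G\,dQ=\sum_t\E[\chi_t\,G(\cdot,t)].
\]
By \eqref{eq:chi} it is a probability measure. We let
\[
\mu=\text{the law of $(z_{i(t)},w_{j(t)})$ under $Q$}.
\]
This is a compactly supported probability measure on $\D^2$. For $f\in L^1(\Omega)$ put $Jf(\omega,t)=E_tf(\omega)$. By \eqref{eq:mean},
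\begin{equation}\label{eq:law}
\text{$Sh$ under $\mu$ has the same distribution as $J\tilde h$ under $Q$.}
\end{equation}

Let $\G_k$ be the $\sigma$-algebra whose measurable functions are those of the form $G(\omega,t)=G_{t|k}(\omega)$, where each $G_\a$ is $\F_\a$-measurable. These $\sigma$-algebras increase with $k$. If $G$ is $\G_l$-measurable, then \eqref{eq:chi} gives $\int G\,dQ=\sum_{|\beta|=l}\E[\chi_\beta G_\beta]$. Since $\chi_\beta=\chi_\a\chi_{\a,\beta}$, it follows that for $k\le l$,
\begin{equation}\label{eq:cond}
\E_Q[G\mid\G_k]=\sum_{\beta\succeq\a,\ |\beta|=l}E_\a[\chi_{\a,\beta}G_\beta]
\qquad\text{on the set }\{t|k=\a\}.
\end{equation}

\section{Proof of the upper estimates}

\subsection{A decomposition of the Poisson integral}

For $f\in L^2(\Omega)$ and $\a\neq\emptyset$ put
\[
c_\a(f)=E_\ha[\e_\a f],\qquad d_\a(f)=E_\a f-E_\ha f-c_\a(f).
\]
Summing along the prefixes of $t$ gives
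\begin{equation}\label{eq:dec}
Jf=\E f+Mf+\sum_{k=1}^nc_{t|k}(f),\qquad\text{where}\quad Mf=\sum_{k=1}^nd_{t|k}(f).
\end{equation}
We have $E_\ha d_\a=-c_\a$, $E_\ha[\e_\a d_\a]=c_\a$ and $\chi_{\ha,\a}=(1+\e_\a)/2$. Therefore $E_\ha[\chi_{\ha,\a}d_\a]=0$. By \eqref{eq:cond}, the functions $d_{t|k}(f)$ are martingale differences for $Q$ and $(\G_k)$.

The function $\e_\a c_\a(f)$ is the orthogonal projection of $f$ onto $\e_\a L^2(\F_\ha)$. By \eqref{eq:fair}, this subspace lies in the range of $E^1_{i(\a)}-E^1_{i(\a)-1}$. These ranges are mutually orthogonal, so
\begin{equation}\label{eq:bessel}
\sum_{\a\ne\emptyset}\|c_\a(f)\|_2^2\le\|f\|_2^2.
\end{equation}

The next lemma is where the range of $T$ enters.

\begin{lemma}\label{lem:hol}
If $F$ is a holomorphic polynomial and $L$ does not divide $|\a|$, then $c_\a(\tilde F)=0$.
\end{lemma}

\begin{proof}
Write $i=i(\a)$ and $j=j(\a)$. By \eqref{eq:mean}, $c_\a(\tilde F)=E_\ha[\e_\a F(z_i,w_j)]$. Fix $\xi_1,\dots,\xi_{i-1}$ and $\eta_1,\dots,\eta_{j-1}$. It suffices to show that $\e_\a F(z_i,w_j)$ has integral zero in $(\xi_i,\eta_j)$.

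The function $\sgn\re\zeta$ has mean zero on $\T$, and $u_i\bar v_j$ is uniformly distributed. So $\e_\a$ is an $L^2$ limit of linear combinations of $u_i^a\bar v_j^a$ and $\bar u_i^av_j^a$, $a\ge1$. Now $u_i^aF(z_i,w_j)$ is holomorphic in $\xi_i$ and vanishes at $\xi_i=0$, so it has integral zero in $\xi_i$. Likewise $v_j^aF(z_i,w_j)$ has integral zero in $\eta_j$. The lemma follows.
\end{proof}

\subsection{The case $p=2$}

\begin{proposition}\label{prop:M}
For all $f\in L^2(\Omega)$ we have $\|Mf\|_{L^2(Q)}\le9\|f\|_2$.
\end{proposition}

\begin{proof}
By orthogonality of martingale differences, $\|Mf\|_{L^2(Q)}^2=\sum_{\a\ne\emptyset}\|\chi_\a d_\a(f)\|_2^2$. In view of \eqref{eq:bessel} and $\chi_\a\le\chi_\ha$, it is enough to prove
\begin{equation}\label{eq:64}
\sum_{\a\ne\emptyset}\|\chi_\ha(E_\a-E_\ha)f\|_2^2\le64\|f\|_2^2.
\end{equation}
Put
\[
X_\a=\chi_\ha E^2_{j(\a)}\big(E^1_{i(\a)}-E^1_{i(\ha)}\big)f,\qquad
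X'_\a=\chi_\ha E^1_{i(\a)}\big(E^2_{j(\a)}-E^2_{j(\ha)}\big)f.
\]
Then $\chi_\ha(E_\a-E_\ha)f=X_\a+E^1_{i(\ha)}X_\a'$. By symmetry, \eqref{eq:64} follows once we show that $\sum_\a\|X_\a\|_2^2\le16\|f\|_2^2$.

For $\beta\ne\emptyset$ let $g_\beta=(E^1_{i(\beta)}-E^1_{i(\beta)-1})f$, so that $\sum_\beta\|g_\beta\|_2^2\le\|f\|_2^2$. Since $\chi_\ha$ does not depend on $\xi_k$ for $k>i(\ha)$, orthogonality in the variables $\xi$ gives
\begin{equation}\label{eq:X}
\|X_\a\|_2^2=\sum_{\beta:\ i(\ha)<i(\beta)\le i(\a)}\|\chi_\ha E^2_{j(\a)}g_\beta\|_2^2.
\end{equation}

Fix $\beta$ and consider the operators
\[
P_l=\chi_{\beta|(l-1)}E^2_{j(\beta|l)},\qquad 1\le l\le|\beta|.
\]
The two factors commute, so $P_l$ is an orthogonal projection on $L^2(\Omega)$. Let $l<l'$. The function $P_lg$ does not depend on $\eta_k$ for $k>j(\beta|l)$. Hence $P_{l'}P_lg=\chi_{\beta|(l'-1)}P_lg$, and \eqref{eq:chi} gives
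\[
\|P_{l'}P_lg\|_2^2\le\E\big[\chi_{\beta|l,\,\beta|(l'-1)}|P_lg|^2\big]=2^{l+1-l'}\|P_lg\|_2^2.
\]
The row sums of the matrix $(\|P_lP_{l'}\|)$ are thus at most $1+2\sum_{a\ge0}2^{-a/2}<8$. By Lemma \ref{lem:schur}, $\sum_l\|P_lg_\beta\|_2^2\le8\|g_\beta\|_2^2$.

Suppose that $\beta$ occurs in the sum \eqref{eq:X} for $\a$, and let $l=|\a|$. By (O2),
\[
\chi_\ha E^2_{j(\a)}g_\beta=E^2_{j(\a)}P_lg_\beta,
\]
and for each $l$ there are at most two such words $\a$. The total contribution of $\beta$ to $\sum_\a\|X_\a\|_2^2$ is therefore at most $16\|g_\beta\|_2^2$. Summing over $\beta$ proves the proposition.
\end{proof}

For a positive divisor $\ell$ of $n$ put
\[
A_\ell f=\sum_{s=1}^{n/\ell}|c_{t|s\ell}(f)|.
\]
The Cauchy-Schwarz inequality and \eqref{eq:bessel} give
\begin{equation}\label{eq:A2}
\|A_\ell f\|_{L^2(Q)}\le(n/\ell)^{1/2}\|f\|_2.
\end{equation}
Taking $\ell=1$ and using \eqref{eq:dec}, we get
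\begin{equation}\label{eq:J2}
\|Jf\|_{L^2(Q)}\le11\,n^{1/2}\|f\|_2.
\end{equation}
For a holomorphic polynomial $F$, Lemma \ref{lem:hol} gives
\begin{equation}\label{eq:JF}
|J\tilde F|\le|\E\tilde F|+|M\tilde F|+A_L\tilde F.
\end{equation}
Together with \eqref{eq:law}, this proves the better bound
\begin{equation}\label{eq:N2}
N_2(\mu)\le11\,(n/L)^{1/2}.
\end{equation}

\subsection{The case $p\ne2$}

\begin{lemma}\label{lem:A}
Let $2\le p<\infty$ and let $\ell$ divide $n$. Then
\[
\|A_\ell f\|_{L^p(Q)}\le C_p\big(1+n^{1/p}\ell^{-1/2}\log n\big)\|f\|_p .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:garsia} under $Q$, with $Y_s=|c_{t|s\ell}(f)|$ and $\mathcal H_s=\G_{s\ell}$. We must estimate the sublinear operators $f\mapsto\max_sY_s$ and $f\mapsto\max_sZ_s$.

The first has norm at most $1$ from $L^2(\Omega)$ to $L^2(Q)$, by \eqref{eq:bessel}, and also from $L^\infty(\Omega)$ to $L^\infty(Q)$. By the Marcinkiewicz theorem its $L^p$ norm is at most $C_p$.

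The second has $L^2$ norm at most $2(n/\ell)^{1/2}$, by Doob's inequality and \eqref{eq:A2}. To estimate its $L^\infty$ norm, let $|f|\le1$. Fix $\a$ with $|\a|=s\ell$ and an integer $a$ with $1\le a\le n/\ell-s$. Put $U=U_{\a,a\ell-1}$. If $\beta\succ\a$ and $|\beta|\ge(s+a)\ell$, then $\chi_{\a,\hat\beta}$ is $\F_{\hat\beta}$-measurable and vanishes off $U$. Hence
\[
\chi_{\a,\beta}|c_\beta(f)|\le\chi_{\a,\hat\beta}|c_\beta(f)|=\chi_{\a,\hat\beta}|c_\beta(1_Uf)|.
\]
Applying \eqref{eq:bessel} to $1_Bg$ for all $B\in\F_\a$ shows that $\sum_{\beta\succ\a}E_\a|c_\beta(g)|^2\le E_\a|g|^2$. By \eqref{eq:cond} and \eqref{eq:surv}, on the set $\{t|s\ell=\a\}$ we get
\[
\E_Q\Big[\sum_{s'\ge s+a}Y_{s'}^2\,\Big|\,\G_{s\ell}\Big]\le E_\a1_U\le\frac4{a\ell}.
\]
By the Cauchy-Schwarz inequality, the indices $s+a\le s'<s+2a$ contribute at most $2\ell^{-1/2}$ to $Z_s$. Summing over $a=1,2,4,\dots$ gives $Z_s\le C\ell^{-1/2}\log n$.

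The Marcinkiewicz theorem now bounds the $L^p$ norm of the second operator by
\[
C_p(n/\ell)^{1/p}(\ell^{-1/2}\log n)^{1-2/p}\le C_p\,n^{1/p}\ell^{-1/2}\log n.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:upper}
For all $0<p<\infty$ and $\delta>0$,
\[
N_p(\mu)\le C_{p,\delta}\,n^\delta\big(1+n^{1/p}L^{-1/2}\big).
\]
\end{proposition}

\begin{proof}
\emph{Case I: $p\ge2$.} Choose $p_1>\max(p,1/\delta)$. The operator $J$ is a contraction on $L^\infty$, so by \eqref{eq:J2} its norm from $L^{p_1}(\Omega)$ to $L^{p_1}(Q)$ is at most $Cn^{1/p_1}$. By \eqref{eq:dec} and Lemma \ref{lem:A} with $\ell=1$,
\[
\|Mf\|_{L^{p_1}(Q)}\le Cn^{1/p_1}\log n\,\|f\|_{p_1}\le Cn^\delta\|f\|_{p_1}.
\]
Interpolation with Proposition \ref{prop:M} gives $\|Mf\|_{L^p(Q)}\le Cn^\delta\|f\|_p$. The claim follows from \eqref{eq:law}, \eqref{eq:JF} and Lemma \ref{lem:A} with $\ell=L$.

\emph{Case II: $p<2$.} Let $0<p_0<p$. For a holomorphic polynomial $F$, let $h$ be the restriction of $|F|^{p_0/2}$ to $\T^2$. Then $|F|^{p_0/2}\le Sh$ on $\D^2$. So \eqref{eq:law} and \eqref{eq:J2} give $N_{p_0}(\mu)\le(121n)^{1/p_0}$. By \eqref{eq:N2} and Lemma \ref{lem:int} with $p_1=2$,
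\[
N_p(\mu)\le Cn^{1/p}L^{-\theta/2}\le Cn^{(1-\theta)/2}\,n^{1/p}L^{-1/2}.
\]
Since $1-\theta=(1/p-1/2)/(1/p_0-1/2)$, we have $1-\theta\le2\delta$ for small $p_0$.
\end{proof}

\section{Proof of the lower estimates and of the main theorems}

\subsection{Test functions}

Put $m=n/L$, and let $m'\ge m/2$ be the number of integers $s$ with $m/2<s\le m$. Let $\mathcal A$ be the set of words whose length is $sL$ for such an $s$. Define
\[
f_0=\sum_{\a\in\mathcal A}\chi_\ha\,u_{i(\a)}v_{j(\a)}.
\]

\begin{lemma}\label{lem:f0}
We have $Q(|Jf_0|\ge m'/4)\ge3/8$, and
\[
\|f_0\|_p\le C_p(mn)^{1/2}n^{-1/p}\qquad(0<p<\infty).
\]
\end{lemma}

\begin{proof}
The term of $f_0$ indexed by $\a$ is $\F_\a$-measurable, and is annihilated by both $E^1_{i(\a)-1}$ and $E^2_{j(\a)-1}$. By (O1), $E_tf_0$ is the sum of the $m'$ terms with $\a\preceq t$. Thus $|Jf_0|\le m'$. Since $L$ divides $|\a|$ for $\a\in\mathcal A$,
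\[
\int\re Jf_0\,dQ=\sum_{\a\in\mathcal A}\E\big[\chi_\ha\,\big(\re u_{i(\a)}v_{j(\a)}\big)_+\big]
=\sum_{\a\in\mathcal A}\frac{2^{1-|\a|}}\pi=\frac{2m'}\pi.
\]
Hence $Q(|Jf_0|\ge m'/4)\ge2/\pi-1/4>3/8$.

Next put
\[
b_k=\sum_{|\a|=k}\chi_\a=1+\frac12\sum_{1\le|\a|\le k}\chi_\ha\e_\a,
\qquad B_p=\max_{0\le k\le n}\|b_k\|_p.
\]
When ordered by $i(\a)$, the terms $\chi_\ha\e_\a$ are martingale differences, and so are the terms of $f_0$. Also $\sum_{|\a|=k}\chi_\ha=2b_{k-1}$. For $p\ge1$, the inequalities of Burkholder and Minkowski give
\[
B_{2p}\le1+C_p(nB_p)^{1/2},\qquad\|f_0\|_{2p}\le C_p(mB_p)^{1/2}.
\]
Since $B_1=1$, induction gives $B_p\le C_pn^{1-1/p}$ for $p=1,2,4,\dots$. This proves the estimate for $f_0$ when $p=2,4,8,\dots$. Finally, $f_0$ vanishes off $U_{\emptyset,\lfloor n/2\rfloor}$, which has probability at most $8/n$. H\"older's inequality extends the estimate to all $p$.
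\end{proof}

\begin{proposition}\label{prop:lower}
If $R$ is large enough, depending on $n$ and $L$, then
\begin{equation}\label{eq:lowN}
N_p(\mu)\ge c_p\,n^{1/p}L^{-1/2}\qquad(0<p\le n)
\end{equation}
and
\begin{equation}\label{eq:lowS}
\|S\|_{L^p(\T^2)\to L^q(\mu)}\ge c_{p,q}\,n^{1/p}\qquad(1\le p\le n,\ 0<q<\infty).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step I.} Fix $1\le k\le K$ and write $N=R^{2k}$. We claim that $\|u_k-z_{K+1}^N\|_2\to0$ as $R\to\infty$. We have $|a_k|\le e^{1/R-R}$ and $r_k^N=e^{-1/R}$, so $u_k-z_k^N\to0$ uniformly. Moreover $z_k^N=E^1_k[z_{K+1}^N]$, whence
\[
\|z_{K+1}^N-z_k^N\|_2^2=1-e^{-2/R}\to0.
\]
This proves the claim, and the same holds for $v_k$ and $w_{K+1}$.

For a trigonometric polynomial $\Phi$ on $\T^{2K}$, define a trigonometric polynomial on $\T^2$ by
\[
\Phi_R(z,w)=\Phi\big(z^{R^2},z^{R^4},\dots,z^{R^{2K}},w^{R^2},w^{R^4},\dots,w^{R^{2K}}\big).
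\]
Since $\Phi$ is bounded and Lipschitz, $\|\widetilde{\Phi_R}-\Phi(u,v)\|_{L^n(\Omega)}\to0$ as $R\to\infty$.

\emph{Step II.} Let $U=U_{\emptyset,n}$. Both $1_U$ and $f_0$ are bounded Borel functions of $(u,v)$. Neither these functions nor the law of $(u,v)$ depends on $R$. Approximate $1_U$ in $L^n$ by a trigonometric polynomial $\Phi(u,v)$. Approximate $f_0$ in $L^n$ by $\Psi(u,v)$, obtained by replacing each $\chi_\ha$ with a trigonometric polynomial in the variables $u_k$, $k<i(\a)$, and $v_k$, $k<j(\a)$.

In each monomial of $\Psi_R$ the exponent of $z$ has the form
$R^{2i(\a)}+\sum_{k<i(\a)}\lambda_kR^{2k}$,
with integers $\lambda_k$ independent of $R$. It is positive for large $R$, and so is the exponent of $w$. By Step I, for large $R$ we obtain a trigonometric polynomial $h=\Phi_R$ and a \emph{holomorphic} polynomial $F=\Psi_R$ with
\[
\|\tilde h-1_U\|_{n}\le2^{-n},\qquad\|\tilde F-f_0\|_{n}\le2^{-n}.
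\]

\emph{Step III.} By \eqref{eq:surv} and Lemma \ref{lem:f0}, for $0<p\le n$,
\[
\|h\|_p\le C_pn^{-1/p},\qquad\|F\|_p\le C_p(mn)^{1/2}n^{-1/p}.
\]
There are $2^n$ words $t$, so $\|Jg\|_{L^n(Q)}\le2\|g\|_n$ for every $g$. If $\|g\|_n\le2^{-n}$, it follows that $Q(|Jg|>1/8)\le2^{4-n}\le1/16$. Also $J1_U=1$ $Q$-almost everywhere, since $U$ contains the event $\{\chi_t=1\}\in\F_t$. Using \eqref{eq:law} and Lemma \ref{lem:f0}, we conclude that
\[
\mu(|Sh|\ge1/2)\ge1/2,\qquad\mu(|F|\ge m/16)\ge1/4.
\]
The function $h$ now gives \eqref{eq:lowS}. The function $F$ gives \eqref{eq:lowN}, because $m/(mn)^{1/2}=L^{-1/2}$.
\end{proof}

For each $n$ and $L$ we fix such an $R$, and denote the resulting probability measure by $\mu_{n,L}$.

\subsection{Proof of Theorem \ref{thm:1}}

Let
\[
\mu=\sum_{k\ge3}k\,2^{-k}\mu_{2^k,2^k}.
\]
Given $p$, choose $\delta>0$ with $\delta p<\min(1,p/2)$. By Proposition \ref{prop:upper},
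\[
N_p(\mu)^p\le C\sum_{k\ge3}k\,2^{k\delta p}\big(2^{-k}+2^{-kp/2}\big)<\infty.
\]
On the other hand, \eqref{eq:lowS} gives $\|S\|^2_{L^2(\T^2)\to L^2(\mu)}\ge ck$ for every $k$. So $S$ is unbounded, and \eqref{eq:chang} fails by Theorem B. \qed

\begin{remark}
For $H^2$ alone, the bound $N_2(\mu_{n,n})\le11$ from \eqref{eq:N2} suffices. That case uses neither Lemma \ref{lem:int} nor Section 3.3.
\end{remark}

\subsection{Proof of Theorem \ref{thm:2}}

(i)$\Rightarrow$(ii). Suppose that $N_p(\mu)<\infty$. Applying the embedding to $F^k$ gives $N_{kp}(\mu)<\infty$ for all positive integers $k$. By Lemma \ref{lem:int}, $[p,\infty)\subset\mathcal P$, which proves (ii).

(ii)$\Rightarrow$(i). A point mass gives $\mathcal P=(0,\infty)$. By Theorem A, the measure with masses $k^{-2}$ at the points $(1-2^{-k},0)$, $k\ge1$, gives $\mathcal P=\emptyset$.

Now let $0<p_0<\infty$. Fix an integer $a>p_0/2$ and put $\nu_k=\mu_{2^{ak},2^k}$ for $k\ge3$. Constant functions show that $N_p(\nu_k)\ge1$. Together with Propositions \ref{prop:upper} and \ref{prop:lower}, this gives
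\begin{equation}\label{eq:rate}
\lim_{k\to\infty}\frac1k\log_2N_p(\nu_k)^p=\max\Big(a-\frac p2,\,0\Big)\qquad(0<p<\infty).
\end{equation}
Define
\[
\mu^\pm=\sum_{k\ge3}\frac{k^{\pm2}}{N_{p_0}(\nu_k)^{p_0}}\,\nu_k,
\qquad x_k^\pm(p)=k^{\pm2}\,\frac{N_p(\nu_k)^p}{N_{p_0}(\nu_k)^{p_0}}.
\]
Both measures are finite by \eqref{eq:rate}, and
\[
\sup_kx_k^\pm(p)\le N_p(\mu^\pm)^p\le\sum_kx_k^\pm(p).
\]
By \eqref{eq:rate}, $x_k^\pm(p)$ grows exponentially if $p<p_0$ and decays exponentially if $p>p_0$. Also $x_k^\pm(p_0)=k^{\pm2}$. Hence $\mu^+$ gives $(p_0,\infty)$ and $\mu^-$ gives $[p_0,\infty)$. \qed

\subsection{Proof of Theorem \ref{thm:3}}

(i)$\Rightarrow$(ii). Suppose that $q\le p$. By Proposition \ref{prop:upper} there is $b<1/p$ with $N_p(\mu_{n,n})\le Cn^b$. Since $\mu_{n,n}$ is a probability measure, $\|F\|_{L^q(\mu_{n,n})}\le Cn^b\|F\|_p$ for $F\in H^p$. Put
\[
\mu=\sum_{k\ge3}k\,2^{-kq/p}\mu_{2^k,2^k}.
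\]
Then $H^p$ embeds boundedly into $L^q(\mu)$, so $T$ is bounded. But \eqref{eq:lowS} gives $\|S\|^q_{L^p(\T^2)\to L^q(\mu)}\ge ck$ for all large $k$. Thus (i) fails.

(ii)$\Rightarrow$(i). Let $p<q$ and assume that $T$ is bounded. For $a\in\D^2$ let $B(a)$ be the product of the discs with centers $a_l$ and radii $(1-|a_l|)/2$, $l=1,2$. The function
\[
F(z,w)=\bigg(\frac{(1-|a_1|^2)(1-|a_2|^2)}{(1-\bar a_1z)^2(1-\bar a_2w)^2}\bigg)^{1/p}
\]
has norm $1$ in $H^p$. Testing on it gives $\mu(B(a))\le C(1-|a_1|)^{q/p}(1-|a_2|)^{q/p}$.

Let $d\nu=(1-|z|)^{q/p-2}dA(z)$, where $dA$ is area measure on $\D$. For $f\ge0$, Harnack's inequality and Fubini's theorem give
\[
\int(Sf)^q\,d\mu\le C\int_{\D^2}\frac{Sf(a)^q\,\mu(B(a))}{(1-|a_1|)^2(1-|a_2|)^2}\,dA(a_1)\,dA(a_2)
\le C\int(Sf)^q\,d(\nu\times\nu).
\]
Duren's theorem \cite{D} says that, for $p<q$, the inclusion $H^p(\D)\subset L^q(\nu)$ holds if and only if $\nu\{z:I_z\subset I\}\le C|I|^{q/p}$ for all arcs $I$. Our $\nu$ satisfies this condition. By the M.~Riesz theorem, the one-variable Poisson integral is then bounded from $L^p(\T)$ to $L^q(\nu)$. Applying this in each variable, with Minkowski's integral inequality in between, bounds the last integral by $C\|f\|_p^q$. So $S$ is bounded. The converse was noted in Section 2.1. \qed

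\section{Applications}

Condition \eqref{eq:chang} is invariant under conjugation of one variable. The class of Carleson measures is not.

\begin{corollary}
Let $\mu$ be the measure in Theorem \ref{thm:1}, and let $\mu^*$ be its image under $(z,w)\mapsto(z,\bar w)$. Then $\mu^*$ is not a Carleson measure for any $H^p$, $0<p<\infty$.
\end{corollary}

\begin{proof}
Otherwise Theorem \ref{thm:2} gives $N_p(\mu^*)<\infty$ for some $p>1$. Splitting the Fourier series of $f\in L^p(\T^2)$ into four quadrants, we can write
\[
Sf(z,w)=F_1(z,w)+\overline{F_2(z,w)}+F_3(z,\bar w)+\overline{F_4(z,\bar w)},
\]
where $F_l\in H^p$ and $\|F_l\|_p\le C\|f\|_p$. Then $S$ is bounded from $L^p(\T^2)$ to $L^p(\mu)$. By Theorem B this contradicts the choice of $\mu$.
\end{proof}

Theorem \ref{thm:2} also rules out weak factorization for every choice of finite exponents.

\begin{corollary}\label{cor:wf}
Let $0<p,q,r<\infty$ with $1/p=1/q+1/r$, and put $s=\min(p,1)$. There is $F\in H^p$ for which no sequences $G_k\in H^q$, $G_k'\in H^r$ satisfy
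\[
|F|\le\sum_k|G_kG_k'|\ \text{ on }\D^2,\qquad\sum_k\big(\|G_k\|_q\|G_k'\|_r\big)^s<\infty.
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thm:2}, choose $\mu$ with $\mathcal P=(p,\infty)$. The closed graph theorem gives $F\in H^p$ with $F\notin L^p(\mu)$. If the sequences existed, H\"older's inequality would give
\[
\|F\|_{L^p(\mu)}^s\le\big(N_q(\mu)N_r(\mu)\big)^s\sum_k\big(\|G_k\|_q\|G_k'\|_r\big)^s<\infty,
\]
because $q,r>p$. This is a contradiction.
\end{proof}

For $q=r=2$, Corollary \ref{cor:wf} contradicts the weak factorization of $H^1$ asserted in \cite{FL}. The gap in that paper was recalled in the introduction.

Finally, the examples extend to all higher dimensions.

\begin{corollary}
Let $d\ge2$. Each set listed in Theorem \ref{thm:2}(ii) is the exact set of $p$ for which some measure on $\D^d$ is a Carleson measure for $H^p(\D^d)$. Moreover, there is a measure $\nu$ on $\D^d$ which is a Carleson measure for all $H^p(\D^d)$, $0<p<\infty$, while the Poisson integral is unbounded from $L^2(\T^d)$ to $L^2(\nu)$.
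\end{corollary}

\begin{proof}
Place the measures of Theorems \ref{thm:1} and \ref{thm:2} on $\D^2\times\{0\}\subset\D^d$. Restriction to this slice is a contraction from $H^p(\D^d)$ to $H^p(\D^2)$, so the upper bounds carry over. The lower bounds carry over by testing on functions of the first two variables.
\end{proof}

\end{document}
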